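\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Two-sided stability of self-similar blow-up for mKdV]{Two-sided stability in Sobolev spaces of self-similar blow-up for the modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
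\subjclass[2020]{35Q53, 35B44, 35C06, 34M55}
\keywords{Self-similar solution, blow-up, modified Korteweg-de Vries equation, squared eigenfunctions}

\begin{document}

\begin{abstract}
We prove that self-similar blow-up for the modified KdV equation on the line is stable under perturbations in $H^s$, $s>1/4$. The perturbation may be prescribed at the blow-up time or, if it is small, at a positive time. In the second case the solution still blows up at the same time and point, with the same profile. The perturbation need not be localized and the self-similar solution may be large. The only condition on the latter is a bound on its tail in the defocusing case, and linear stability in $L^2$ fails beyond that bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the problem and motivation}

We study the modified Korteweg-de Vries equation
\begin{equation}\tag{mKdV}\label{mKdV}
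\partial_t u+\partial_x^3u=2\mu\,\partial_x(u^3),\qquad x\in\R,\quad u(t,x)\in\R,
\end{equation}
which is defocusing for $\mu=1$ and focusing for $\mu=-1$. The factor $2$ disappears on multiplying $u$ by $\sqrt2$.

The scaling $u_\lambda(t,x)=\lambda u(\lambda^3t,\lambda x)$ maps solutions to solutions, and its fixed points are
\begin{equation}\label{eq:ss}
S(t,x)=t^{-1/3}V\big(t^{-1/3}x\big),\qquad V''=\frac y3V+2\mu V^3-\frac\alpha3,\quad\alpha\in\R.
\end{equation}
We call $S$ a \emph{self-similar solution} when $V$ is real and bounded. Such a solution is smooth for $t>0$, and it concentrates at the origin:
\begin{equation}\label{eq:trace}
S(t)\to c\,\delta_0+\alpha\,\mathrm{p.v.}\frac1x\quad\text{in }\mathcal D'(\R)\text{ as }t\to0^+,
\end{equation}
for some $c\in\R$. Small profiles were constructed in \cite{PV07,CCV19}. Using the Ablowitz--Segur solutions of Painlev\'e II, Dunst and Kokocki obtained a profile for all $c\in\R$ and $|\alpha|<1/2$ when $\mu=1$ \cite{DK1}, and for all $|c|<\pi/2$ and $\alpha\in\R$ when $\mu=-1$ \cite{DK2}. As $y\to-\infty$, these profiles oscillate faster and faster and decay only like $|y|^{-1/4}$.

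\medskip

Self-similar solutions govern the long-time behavior of small solutions \cite{DZ93,HN99}. Their blow-up describes the formation of corners and logarithmic spirals in a curve flow that models the boundary of a vortex patch \cite{GP92,PV07}. One would like to know whether this singularity survives a perturbation. As Correia and C\^ote point out in \cite{CC22}, the question has two forms.
\begin{enumerate}
\item[(P1)] Given $z$, is there a solution with $u(t)-S(t)\to z$ as $t\to0^+$?
\item[(P2)] Given $z$, does the solution with $u(1)=S(1)+z$ blow up like $S$ as $t\to0^+$?
\end{enumerate}

They solved (P1) in \cite{CC22}, globally in time, when $S$ is small and
\[
\|z\|_{L^1}+\|\jap\xi^2\hat z\|_{L^1}+\|\jap\xi\partial_\xi\hat z\|_{L^1}
\]
is small. In \cite{CC24} they treated, locally in time, perturbations of any size with $|\hat z|+|\partial_\xi\hat z|\lesssim\jap\xi^{-\nu}$ for some $\nu>0$, still for small $S$. Both proofs use the scaling vector field, so both require $z$ to be localized in space. Neither addresses (P2). The only statement on (P2) that we know is Proposition 6 in the arXiv version of \cite{CCV20}, which concerns small $S$ and a thin class of smooth low-frequency perturbations. For the cubic Schr\"odinger equation, the analogues of both problems were studied by Banica and Vega, see \cite{BV12}. They use the pseudo-conformal transformation, which has no counterpart for \eqref{mKdV}.

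\medskip

In this paper we solve (P1) and (P2) together, for perturbations in the unweighted spaces $H^s$, $s>1/4$, and for self-similar solutions of any size.

\subsection{Definitions and statement of the main result}

With $u=S+v$, the equation becomes
\begin{equation}\label{eq:v}
\mathcal Lv:=\partial_tv+\partial_x^3v-6\mu\,\partial_x(S^2v)=\partial_x\mathcal N(v),\qquad\mathcal N(v):=2\mu(3Sv^2+v^3).
\end{equation}
The operator $\mathcal L$ is scale invariant, so shrinking the interval $(0,T)$ does not bring it closer to the Airy operator. An energy estimate only bounds the growth of $\|v\|_{L^2}$ between two times by a power of their ratio, and the power increases with $S$. The estimates of Kenig, Ponce and Vega \cite{KPV93} do not apply directly either, because $S\notin L^4_xL^\infty_t$ (see \cite{CCV20,CC24}).

Our approach is to solve $\mathcal Lv=0$ exactly. It is classical that squared eigenfunctions of the Lax operator solve the linearized equation, and that they are complete for decaying potentials \cite{AKNS,Kaup}. For a self-similar potential they also satisfy an ODE in the spectral parameter, due to Flaschka and Newell \cite{FN80}. From this ODE we deduce that they are plane waves with amplitudes of logarithmically bounded variation, up to an explicit remainder. Carleson's theorem then transfers the smoothing and maximal estimates of the Airy flow to $\mathcal L$, with an arbitrarily small loss of regularity. The loss does no harm, since the Duhamel term gains regularity when $s>1/4$. Finally, scaling gives a positive power of $t$ on each dyadic time interval, so these intervals can be summed up to $t=0$.

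At low frequency the eigenfunctions feel the tail $\alpha/x$ of $S$, in a way that depends on the sign of the nonlinearity. We set
\[
a:=\begin{cases}2|\alpha|&\text{if }\mu=1,\\0&\text{if }\mu=-1,\end{cases}\qquad s_*:=\frac12-a.
\]

We now define the class in which uniqueness holds. Let $J=[1/8,1]$. For a function on $I\times\R$, where $I\subset J$ is an interval, and for $N\in\{1,2,4,\dots\}$, put
\[
|v|_N:=\|v\|_{L^\infty_tL^2_x}+N^{-3/4}\|v\|_{L^2_xL^\infty_t}+N\|v\|_{L^\infty_xL^2_t},\qquad\|v\|_N:=|v|_N+N^{-1}|\partial_xv|_N.
\]
These are the norms satisfied by an Airy wave of frequency $N$. For $0<\sigma<1/2$, let
\[
\|v\|_{Y^\sigma(I)}:=\inf\Big\{\sup_NN^\sigma\|v_N\|_N:\ v=\sum_Nv_N\Big\},\qquad
\|v\|_{X^\sigma(T)}:=\sup_{\lambda}\lambda^{-1/2}\|v_\lambda\|_{Y^\sigma(J)},
\]
where $\lambda$ runs over $T^{1/3}2^{-j}$, $j\ge0$. Both norms define Banach spaces, and $Y^\sigma(I)\subset L^\infty(I,H^r)$ for $r<\sigma$. The weight $\lambda^{-1/2}$ is the scaling of $L^2$. We denote by $X(T)$ the set of $v\in C([0,T],L^2)$ that belong to $X^\sigma(T)$ for some $\sigma\in(1/4,1/2)$.

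\begin{thm}[Stability of self-similar blow-up]\label{thm:main}
Let $S$ be a self-similar solution of any size. If $\mu=1$, assume that $|\alpha|<1/4$. Let $1/4<s<1/2$. There exists $\delta=\delta(S,s)>0$ with the following property. Let $T>0$, let $t_0\in[0,T]$, and let $z\in H^s(\R)$ be real with
\begin{equation}\label{eq:small}
T^{1/6}\|z\|_{L^2}+T^{(1+2s)/6}\|z\|_{\dot H^s}\le\delta.
\end{equation}
Then there is a unique $v\in X(T)$ such that $v(t_0)=z$ and $u=S+v$ solves \eqref{mKdV} in $\mathcal D'((0,T)\times\R)$. It is real and has the following properties, with $C=C(S,s,r,T)$.
\begin{enumerate}
\item[(i)] If $0\le r<\min(s,s_*)$, then $v\in C([0,T],H^r)$. The solutions $v,\tilde v$ issued from two such data $z,\tilde z$ satisfy
\begin{equation}\label{eq:lip}
\sup_{0\le t\le T}\|v(t)-\tilde v(t)\|_{H^r}\le C\|z-\tilde z\|_{H^s}.
\end{equation}
\item[(ii)] If $0\le r<s$, then $v\in C((0,T],H^r)$ and
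\begin{equation}\label{eq:rate}
\big\|t^{1/3}u(t,t^{1/3}\cdot)-V\big\|_{H^r}\le C\,t^{1/6}\|z\|_{H^s},\qquad0<t\le T.
\end{equation}
\end{enumerate}
\end{thm}

For $t_0=0$, the theorem solves (P1) for every $z\in H^s$, since \eqref{eq:small} holds when $T$ is small. The perturbations of \cite{CC22} lie in $H^1$, so they are included.

For $t_0=T=1$, it solves (P2) for every small $z\in H^s$. The perturbed solution blows up at $(t,x)=(0,0)$ with the profile $V$, and
\[
u(t)\to c\,\delta_0+\alpha\,\mathrm{p.v.}\frac1x+v(0)\quad\text{as }t\to0^+,\qquad v(0)\in H^r.
\]
No parameter has to be modulated. When $s_*>1/4$, and in particular in the focusing case, the theorem applies again to $v(0)$. By uniqueness, the maps $v(0)\mapsto v(1)$ and $v(1)\mapsto v(0)$ are then inverse to each other on small data.

The exponent $s_*$ and the condition $|\alpha|<1/4$ come from the equation.

\begin{prop}[Optimality]\label{prop:sharp}
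Let $S\ne0$ be a self-similar solution.
\begin{enumerate}
\item[(i)] Let $r>1/2$. If $S+v$ solves \eqref{mKdV} and $v\in C([0,T],H^r)$, then $v(0,0)=0$. Thus Theorem \ref{thm:main}\,(i) fails for $r>1/2$, even for Schwartz data.
\item[(ii)] Let $\mu=1$ and $0<|\alpha|<1/2$. The equation $\mathcal Lv=0$ has a solution that belongs to $C((0,1],H^s)$ for all $s<1/2$ and satisfies
\[
\|v(t)\|_{H^{\max(s_*,0)}}\to\infty\quad\text{as }t\to0^+.
\]
In particular, $S$ is linearly unstable in $L^2$ if $|\alpha|\ge1/4$. If $|\alpha|<1/4$, then \eqref{eq:lip} fails for $r=s_*$ and $t_0=T=1$.
\end{enumerate}
\end{prop}

\begin{nb}
One may hope for stability for all $s>-1/2$, and for perturbations of any size on any time interval. We do not prove this. Below $s=1/4$ the flow is not uniformly continuous even for $S=0$ \cite{KPV01,CCT03}, so another method would be needed. Theorem \ref{thm:main} does not reproduce the global-in-time conclusion of \cite{CC22}, and the class of \cite{CC24} contains functions outside $H^{1/4}$. We also lose an arbitrarily small amount of regularity; a logarithmic divergence of this kind is pointed out in \cite{CC24}.
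\end{nb}

Section \ref{sec:eig} describes the squared eigenfunctions and proves that they are complete. Section \ref{sec:est} contains the linear and multilinear estimates. Theorem \ref{thm:main} and Proposition \ref{prop:sharp} are proved in Section \ref{sec:proof}.

\medskip

\emph{Notation.} We write $\jap x=(1+x^2)^{1/2}$ and $L^2_r=L^2(\jap\xi^{2r}d\xi)$. We fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. The exponent $\e>0$ is arbitrarily small and may change from line to line. Implicit constants depend on $S$, on the exponents and on the eigenfunction under consideration. Functions other than $S$ may be complex-valued.

\section{Solution of the linearized equation}\label{sec:eig}

We begin with the properties of the profile that we shall use.

\begin{lem}[The profile]\label{lem:V}
For $j=0,1,2$ we have $|V^{(j)}(y)|\lesssim\jap y^{-1/4+j/2}$. There are $c_\pm\in\R$ such that
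\[
\vartheta(y):=\int_0^yV=\alpha\log|y|+c_\pm+o(1)\quad\text{as }y\to\pm\infty,
\]
and \eqref{eq:trace} holds with $c=c_+-c_-$.
\end{lem}

\begin{proof}
Since $V$ is bounded, $V''-yV/3=O(1)$. If $\Lambda$ is large, then $\Lambda/y+\eta y$ is a barrier for $\pm V$ on $[3,\infty)$, for every $\eta>0$. The maximum principle gives $V=O(1/y)$ there. Hence $V''$, and then $V'$, are bounded on $[3,\infty)$.

For $\tau=-y\ge1$, let a dot denote $d/d\tau$ and put $H=\dot V^2+\frac\tau3V^2-\mu V^4+\frac{2\alpha}3V$. Then $\dot H=V^2/3$, so $\dot V=O(\tau^{1/2})$. It follows that $\tilde H=H+V\dot V/(2\tau)$ satisfies
\[
\frac{d\tilde H}{d\tau}=\frac{\tilde H}{2\tau}+O(\tau^{-1}).
\]
Thus $\tilde H=O(\tau^{1/2})$, which gives the bounds on $V$ and $V'$. The bound on $V''$ follows from \eqref{eq:ss}, and so does
\begin{equation}\label{eq:prim}
V=\frac\alpha y+\Big(\frac{3V'}y\Big)'+O(|y|^{-7/4}),\qquad|y|\ge1.
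\end{equation}
This gives the expansion of $\vartheta$. Finally, $S(t)$ is the derivative of $\vartheta(t^{-1/3}x)+\frac\alpha3\log t$, which tends to $\alpha\log|x|+c_{\sgn x}$ in $L^1_{\rm loc}$.
\end{proof}

Put $\Omega=y+3\zeta^2+6\mu V^2$ and $\beta=6\zeta V+2\alpha/\zeta$. For $F=(A,B,C)^T$, consider the system $\partial_yF=\mathbb XF$, $\partial_\zeta F=\mathbb YF$, where
\[
\mathbb X=\begin{pmatrix}0&\zeta&0\\-\zeta&0&2V\\0&2\mu V&0\end{pmatrix},\qquad
\mathbb Y=\begin{pmatrix}0&\Omega&-6V'\\-\Omega&0&\beta\\-6\mu V'&\mu\beta&0\end{pmatrix}.
\]
This is the Flaschka--Newell pair \cite{FN80}, written for squared eigenfunctions. The compatibility condition $\partial_\zeta\mathbb X-\partial_y\mathbb Y+\mathbb X\mathbb Y-\mathbb Y\mathbb X=0$ reduces to
\begin{equation}\label{eq:compat}
2V\Omega-\zeta\beta=6V'',
\end{equation}
which is \eqref{eq:ss}. Hence the solutions defined for $y\in\R$ and $\zeta\in\C\setminus-i[0,\infty)$, holomorphic in $\zeta$, form a space of dimension $3$. We call them \emph{eigenfunctions}. Both equations preserve the bilinear form
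\[
[F,\tilde F]:=A\tilde A+B\tilde B-\mu C\tilde C,
\]
and both are invariant under $(A,B,C,\zeta)\mapsto(A,-B,-C,-\zeta)$.

For $t>0$ we write $F(t,x,\xi):=F(t^{-1/3}x,t^{1/3}\xi)$. Then
\begin{equation}\label{eq:xode}
\partial_xA=\xi B,\qquad\partial_xB=-\xi A+2SC,\qquad\partial_xC=2\mu SB.
\end{equation}
Moreover,
\begin{align*}
t\,\partial_tA&=\tfrac13(\zeta\partial_\zeta A-y\partial_yA)=(\zeta^3+2\mu\zeta V^2)B-2\zeta V'C,\\
t\,\partial_x^3A&=(-\zeta^3+4\mu\zeta V^2)B+2\zeta V'C.
\end{align*}
Adding these identities, and then differentiating in $x$, we get
\begin{equation}\label{eq:tode}
\partial_tA+\partial_x^3A=6\mu S^2\partial_xA,\qquad\mathcal LB=0.
\end{equation}
So $B$ solves the linearized equation and $A$ solves its adjoint.

In the rest of this section we assume $a<1$. Let
\[
\mathbb J=\begin{pmatrix}0&0&0\\0&0&1\\0&\mu&0\end{pmatrix},\qquad\Gamma(y,\zeta)=\exp\big(2(\vartheta(y)+\alpha\log\zeta)\mathbb J\big),\qquad0\le\arg\zeta\le\pi.
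\]

\begin{lem}[Low frequencies and the limit $t\to0$]\label{lem:low}
There is a linear isomorphism $F\mapsto G_0$ from the eigenfunctions onto $\C^3$ such that, for $\Im\zeta\ge0$ and $0<|\zeta|\jap y\le1$,
\begin{equation}\label{eq:frob}
F=\Gamma\Big(G_0+O\big((|\zeta|\jap y)^{1-a}\big)\Big),\qquad|A|\lesssim1,\qquad|B|+|C|\lesssim(|\zeta|\jap y)^{-a}.
\end{equation}
For real $x,\xi\ne0$, the limit $F(0,x,\xi):=\lim_{t\to0^+}F(t,x,\xi)$ exists.
\end{lem}

\begin{proof}
The matrices $\Gamma^{\pm1}$ fix the first coordinate. The nonzero eigenvalues of $\mathbb J$ are $\pm\sqrt\mu$, and $\vartheta=\alpha\log\jap y+O(1)$. So $\|\Gamma^{\pm1}\|\lesssim(|\zeta|\jap y)^{-a}$ when $|\zeta|\jap y\le1$.

Write $\mathbb X=\zeta\mathbb E+2V\mathbb J$ and $\mathbb Y=\mathbb Y_1+\beta\mathbb J$. The matrices $\mathbb E$ and $\mathbb Y_1$ only couple the first coordinate with the other two, so conjugating them by $\Gamma$ costs a single factor $(|\zeta|\jap y)^{-a}$. The vector $G=\Gamma^{-1}F$ solves
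\begin{equation}\label{eq:G}
\partial_yG=\zeta\,\Gamma^{-1}\mathbb E\Gamma\,G,\qquad\partial_\zeta G=\big(\Gamma^{-1}\mathbb Y_1\Gamma+6\zeta V\mathbb J\big)G.
\end{equation}
The coefficient of the second equation is $O(\jap y(|\zeta|\jap y)^{-a})$, which is integrable at $\zeta=0$. Hence $G$ has a limit $G_0$ as $\zeta\to0$, and $G_0$ determines $G$. By the first equation, $G_0$ does not depend on $y$. Gronwall's lemma now gives \eqref{eq:frob}.

Fix $x\ne0$ and write the second equation of \eqref{eq:G} in the variable $\xi$. This multiplies its coefficient by $t^{1/3}$. As $t\to0$, Lemma \ref{lem:V} gives $t^{1/3}\Omega\to x$, $t^{1/3}V'\to0$, $t^{1/3}\zeta V\to0$ and
\begin{equation}\label{eq:Gamma0}
\Gamma\to\Gamma_0:=\exp\big(2(c_{\sgn x}+\alpha\log|x|+\alpha\log\xi)\mathbb J\big).
\end{equation}
The coefficient is $O(|\xi|^{-a})$ for bounded $\xi$, uniformly in $t\le1$, and the value $G_0$ at $\xi=0$ is fixed. So $G$ converges, by dominated convergence and Gronwall's lemma.
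\end{proof}

The next lemma is the source of all our linear estimates. Set
\[
M=\jap y^{1/2},\qquad\theta=y\zeta+\zeta^3,\qquad\rho=\min\Big(1,\frac{M^{1/2}}{|y+3\zeta^2|}\Big),\qquad\kappa(\tau)=\min(\tau^{-a},\tau^{-1}).
\]

\begin{lem}[Structure of the eigenfunctions]\label{lem:wkb}
Let $F$ be an eigenfunction. For $y\in\R$ and $\zeta\in\R\setminus\{0\}$,
\begin{gather}
|A|\lesssim1,\qquad|B|+|C|\lesssim1+(|\zeta|\jap y)^{-a},\label{eq:bdd}\\
F=e^{i\theta}m_++e^{-i\theta}m_-+(A^\flat,B^\flat,C^\flat)^T.\label{eq:split}
\end{gather}
The vectors $m_\pm(y,\zeta)$ are bounded, and the total variation of $m_\pm(y,\cdot)$ on $[-N,N]$ is $O(\log(2+N))$, uniformly in $y$. For $|\zeta|\le1$,
\begin{equation}\label{eq:remlow}
|A^\flat|+|B^\flat|\lesssim\jap y^{-3/4}+\kappa(|\zeta|\jap y).
\end{equation}
For $|\zeta|\ge1/2$,
\begin{equation}\label{eq:remhigh}
|A^\flat|\lesssim\Big(1+\frac{|\zeta|}M\Big)\rho,\qquad|B^\flat|\lesssim\rho,\qquad|2VC^\flat-\zeta A^\flat|\lesssim M\rho.
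\end{equation}
\end{lem}

\begin{proof}
By symmetry we may take $\zeta>0$. We fix $y$ and use only the equation in $\zeta$. Put
\[
\Omega_0=y+3\zeta^2,\qquad p=|V'|+|\beta|\lesssim M^{1/2}+\zeta M^{-1/2}+\zeta^{-1}.
\]
For a large constant $\Lambda$, let
\[
\mathcal G=\{\zeta>0:\ \zeta\jap y\ge\Lambda,\ |\Omega_0|\ge\Lambda M^{1/2}\}.
\]
This is a union of at most two intervals. On $\mathcal G$ we have $\Omega_0\ge2\zeta^2$ if $\zeta\ge M$, and $|\Omega_0|\sim\jap y$ if $\zeta\le1$. Therefore $p+V^2\lesssim\Lambda^{-1/2}|\Omega_0|$ on $\mathcal G$. We fix $\Lambda$ so that, on $\mathcal G$, we have $|\Omega-\Omega_0|\le|\Omega_0|/2$ and the vector $e=(e_1,e_2):=(\beta,6V')/\Omega$ has length at most $1/2$.

\smallskip
\emph{Step 1. Outside $\mathcal G$.} Let $\zeta\ge1/\jap y$ and $\zeta\notin\mathcal G$. Either $\zeta\sim1/\jap y$, or $\zeta\sim M$ and $\zeta$ lies in an interval of length $O(M^{-1/2})$ on which $\rho\sim1$. The integral of $p$ over this set is $O(1)$. The part of $\mathbb Y$ that contains $\Omega$ is real and antisymmetric, so $|\partial_\zeta|F|^2|\lesssim p|F|^2$. Thus $|F|$ changes by a bounded factor across this set.

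\smallskip
\emph{Step 2. Diagonalization on $\mathcal G$.} The matrix $\mathbb Y/\Omega$ depends only on $e$. It has the simple eigenvalues $\pm i(1-\mu|e|^2)^{1/2}$ and $0$, and its kernel is spanned by $(e_1,e_2,1)^T$. Choose a matrix of eigenvectors $Q(e)=(Q_+,Q_-,Q_0)$ that is smooth and invertible for $|e|\le1/2$, with $Q_0=(e_1,e_2,1)^T$. Then $g=(g_+,g_-,g_0)^T:=Q(e)^{-1}F$ satisfies
\[
\partial_\zeta g=\operatorname{diag}(i\omega,-i\omega,0)\,g+O(|\partial_\zeta e||g|),\qquad\omega=\Omega(1-\mu|e|^2)^{1/2}\in\R.
\]
The components of $e$ are real rational functions of $\zeta$ of degree at most $3$, and they are bounded on $\mathcal G$. Hence $\int_{\mathcal G}|\partial_\zeta e|\,d\zeta\lesssim1$, and $|F|$ changes by a bounded factor along each interval of $\mathcal G$. Starting from \eqref{eq:frob} at $\zeta=1/\jap y$, we obtain \eqref{eq:bdd}.

\smallskip
\emph{Step 3. The amplitudes.} Set $m_\pm=\one_{\mathcal G}\,e^{\mp i\theta}g_\pm Q_\pm(e)$. Since $\partial_\zeta\theta=\Omega_0$, on $\mathcal G$ we have
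\[
|\partial_\zeta m_\pm|\lesssim|\partial_\zeta e|+|\omega-\Omega_0|.
\]
The terms in $\zeta^2V^2$ cancel in
\[
\omega^2-\Omega_0^2=12\mu yV^2+36V^4-\mu\big(36V'^2+24\alpha V+4\alpha^2\zeta^{-2}\big)=O(M+\zeta^{-2}).
\]
As $\omega$ and $\Omega_0$ have the same sign, $|\omega-\Omega_0|\lesssim(M+\zeta^{-2})/|\Omega_0|$.

The integral of $\zeta^{-2}/|\Omega_0|$ over $\mathcal G$ is $O(1)$. So is that of $M/|\Omega_0|$ over the part where $|\Omega_0|\gtrsim M^2+\zeta^2$. The remaining part has $y<0$ and $\zeta\sim M$. It contributes $O(\log(2+M))$, and it meets $(0,N]$ only if $M\lesssim N$. This bounds the variation.

\smallskip
\emph{Step 4. The remainder.} On $\mathcal G$, the remainder in \eqref{eq:split} equals $g_0\,(\beta,6V',\Omega)^T/\Omega$. By \eqref{eq:compat}, $2VC^\flat-\zeta A^\flat=6g_0V''/\Omega$. So \eqref{eq:remlow} and \eqref{eq:remhigh} follow from Lemma \ref{lem:V}.

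Outside $\mathcal G$, the remainder is $F$ itself. There, $\zeta\le1$ implies $\zeta\jap y\lesssim1$, while $\zeta\ge1/2$ implies $\zeta\sim M$ and $\rho\sim1$. So the bounds follow from \eqref{eq:bdd}.
\end{proof}

We now prove completeness. We adapt the classical contour argument (see \cite{Kaup}) to a potential that is not integrable.

\begin{prop}[Completeness]\label{prop:compl}
There are eigenfunctions $F^\pm=(A^\pm,B^\pm,C^\pm)^T$ such that, for all $f,h\in C_c^\infty(\R)$,
\begin{equation}\label{eq:compl}
\lim_{R\to\infty}\frac1{i\pi}\int_{-R}^R\Big(\int hB^+\,dy\Big)\Big(\int fA^-\,dy\Big)d\zeta=\int hf\,dy.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Decaying solutions.} In the variables $U_\pm=A\mp iB$, the equation in $y$ reads
\[
U_\pm'=\pm i\zeta U_\pm\mp2iVC,\qquad C'=i\mu V(U_+-U_-).
\]
It is solved by $(U_+,U_-,C)=U\,(1,\mu\phi^2,\phi)$ provided that
\[
U'=(i\zeta-2iV\phi)U,\qquad\phi(y)=-i\int_y^\infty e^{i\zeta(y'-y)}V(y')\big(\mu+\phi(y')^2\big)\,dy'.
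\]
Let $\Im\zeta>b$, where $b$ is large in terms of $\|V\|_{L^\infty}$. By contraction, the integral equation has a solution with $\|\phi\|_{L^\infty}\le1/2$, holomorphic in $\zeta$. Then $|U|$ decreases in $y$ at a rate at least $\Im\zeta/2$. Call $\Phi^+$ the resulting solution with $U(0)=1$.

In the same way there is a solution $\Phi^-$ of the form $\tilde U(\mu\tilde\phi^2,1,\tilde\phi)$, with $|\tilde\phi|\le1/2$, which decays as $y\to-\infty$. Since $[\Phi^+,\Phi^-]=\frac12U\tilde U(1-\mu\phi\tilde\phi)^2$, we have
\begin{equation}\label{eq:transv}
|\Phi^+(y)||\Phi^-(y)|\sim\big|[\Phi^+,\Phi^-]\big|,\qquad y\in\R,\quad\Im\zeta>b.
\end{equation}

The form $[\cdot,\cdot]$ vanishes on the space of solutions of the $y$-equation that tend to $0$ at $+\infty$. As the form is nondegenerate on $\C^3$, this space is the line spanned by $\Phi^+$. By compatibility, $\partial_\zeta\Phi^+-\mathbb Y\Phi^+$ solves the $y$-equation, and by Cauchy's estimates it tends to $0$ at $+\infty$. So it is a multiple of $\Phi^+$, with a factor holomorphic in $\zeta$. Multiplying $\Phi^+$ by a nonvanishing holomorphic function of $\zeta$, we obtain a solution of both equations. It extends to an eigenfunction $F^+$.

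We define $F^-$ likewise from $\Phi^-$. We have $[F^\pm,F^\pm]=0$, and by \eqref{eq:transv} we can normalize $[F^+,F^-]=1$. Let $F^0$ be an eigenfunction orthogonal to $F^\pm$ with $[F^0,F^0]=1$. It is a constant multiple of $\operatorname{diag}(1,1,-\mu)(F^+\times F^-)$, so it is bounded for $\Im\zeta>b$.

\smallskip
\emph{Step 2. The Green function.} Let $P(y,y',\zeta)$ be the solution of the $y$-equation that equals $(1,0,0)^T$ at $y=y'$. It is entire in $\zeta$, and its second component is odd in $\zeta$. Expanding it in the basis of eigenfunctions gives
\[
P=F^+(y)A^-(y')+F^-(y)A^+(y')+F^0(y)A^0(y').
\]
Define
\[
\mathcal K=(\mathcal K_1,\mathcal K_2,\mathcal K_3)^T:=F^+(y)A^-(y')-\one_{y<y'}P.
\]
Then $(\partial_y-\mathbb X)\mathcal K=\delta(y-y')(1,0,0)^T$.

We claim that $\mathcal K$ is bounded on $\{\Im\zeta\ge0,\ |\zeta|\ge1\}$, uniformly for $y,y'$ in a compact set. For $\Im\zeta>b$, this follows from \eqref{eq:transv} and the monotonicity of $|U|$ and $|\tilde U|$, using $\mathcal K=-F^-(y)A^+(y')-F^0(y)A^0(y')$ when $y<y'$. For real $\zeta$, it follows from \eqref{eq:bdd}. The equation in $\zeta$ shows that $|\mathcal K|\lesssim e^{C|\zeta|^3}$. The Phragm\'en--Lindel\"of theorem, applied in the two sectors of opening $\pi/4<\pi/3$ adjacent to the real axis, proves the claim.

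\smallskip
\emph{Step 3. Contour integration.} Let $k(\zeta)=\iint h(y)\mathcal K_2f(y')\,dy\,dy'$. The first two equations for $\mathcal K$ give
\[
\zeta k=-\int hf-\iint h'\mathcal K_1f,\qquad\zeta\iint h'\mathcal K_1f=\iint(h''\mathcal K_2+2Vh'\mathcal K_3)f=O(1).
\]
Hence $k=-\zeta^{-1}\int hf+O(|\zeta|^{-2})$ at infinity in the closed upper half-plane. By \eqref{eq:frob}, $k=O(|\zeta|^{-a})$ near $0$. Cauchy's theorem then gives $\int_{-R}^Rk\,d\zeta\to i\pi\int hf$. The contribution of $P$ to $k$ is odd in $\zeta$, so it drops out of this integral. What remains is \eqref{eq:compl}.
\end{proof}

\section{Linear and multilinear estimates}\label{sec:est}

In this section we assume $a<1/2$. For an eigenfunction $F$ and a function $g(\xi)$, we write
\[
A[g](t,x)=\int_\R A(t,x,\xi)g(\xi)\,d\xi,
\]
and we define $B[g]$ and $C[g]$ in the same way. The substitutes for the Fourier transform and its inverse are
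\[
\F_tf(\xi):=\frac1{i\pi}\int_\R A^-(t,x,\xi)f(x)\,dx,\qquad\W_tg:=B^+[g](t),\qquad t\ge0.
\]
They are first defined on test functions and then extended by the bounds below.

We use two published estimates. The first is Carleson's theorem \cite{Car66} (see \cite{KT80} for the line):
\begin{equation}\label{eq:carl}
\|\mathcal Cg\|_{L^2}\lesssim\|g\|_{L^2},\qquad\mathcal Cg(x):=\sup_{R\in\R}\Big|\int_{-\infty}^Re^{ix\xi}g(\xi)\,d\xi\Big|.
\end{equation}
The second is the maximal estimate of Kenig, Ponce and Vega \cite{KPV91}:
\begin{equation}\label{eq:kpv}
\|e^{-t\partial_x^3}f\|_{L^2_xL^\infty_{t\in[0,1]}}\lesssim\|f\|_{H^{3/4+\e}}.
\end{equation}
Let $D_1=[-1,1]$, and let $D_N=\{N/2<|\xi|\le N\}$ for dyadic $N\ge2$. Space-time norms are taken over $J\times\R$ unless another interval is specified.

\begin{lem}[Dyadic estimates]\label{lem:dyad}
Let $\supp g\subset D_N$ and $\|g\|_{L^2}=1$. Then
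\begin{gather}
|A[g]|+|B[g]|+|C[g]|\lesssim N^{1/2},\label{eq:ptw}\\
|B[g]|_N+\|\partial_xB[g]\|_{L^\infty_xL^2_t}+\|A[g]\|_{L^\infty_tL^2_x}+N^{-3/4}\|A[g]\|_{L^2_xL^\infty_t}\lesssim N^\e.\label{eq:dyad}
\end{gather}
\end{lem}

\begin{proof}
Estimate \eqref{eq:ptw} follows from \eqref{eq:bdd} and the Cauchy--Schwarz inequality. For \eqref{eq:dyad} we insert \eqref{eq:split}, noting that $\theta=x\xi+t\xi^3$.

\smallskip
\emph{Step 1. The oscillating terms.} Let
\[
g^*(t,x)=\sup_R\Big|\int_{-\infty}^Re^{i(x\xi+t\xi^3)}g(\xi)\,d\xi\Big|.
\]
Integration by parts gives $|\int e^{i\theta}mg\,d\xi|\lesssim(\sup|m|+\Var m)\,g^*$. So the oscillating terms contribute at most $N^\e(g^*+\bar g^*)$ to $A[g]$ and $B[g]$. By \eqref{eq:xode}, they contribute at most $N$ times this to $\partial_xB[g]$. It suffices to show that $|g^*|_N\lesssim N^\e$.

The $L^\infty_tL^2_x$ bound is \eqref{eq:carl}. For $N\ge2$, the $L^\infty_xL^2_t$ bound follows from \eqref{eq:carl} in the variable $t$, after the substitution $\tau=\xi^3$. For $N=1$ it follows from $g^*\le\|g\|_{L^1}$.

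For the remaining norm we use the Rademacher--Menshov argument. Cut $[-N,N]$ into intervals $Q$ of length $N^{-3}$, and group them dyadically into $O(\log(2+N))$ generations of blocks. Each interval $[-N,R]$ is the union of at most one block from each generation and of a part of one $Q$. On $Q$, the function $e^{it\xi^3}$ has variation $O(1)$. Hence
\[
g^*\lesssim\sum_{\text{generations}}\Big(\sum_{\text{blocks }Q'}\sup_{t\in J}\Big|\int_{Q'}e^{i\theta}g\,d\xi\Big|^2\Big)^{1/2}+\Big(\sum_Q|\mathcal C(\one_Qg)|^2\Big)^{1/2}.
\]
By \eqref{eq:kpv} and \eqref{eq:carl}, the right side is $O(N^{3/4+\e})$ in $L^2_x$.

\smallskip
\emph{Step 2. The remainder for $N=1$.} The $L^\infty_xL^2_t$ bounds already follow from \eqref{eq:ptw} and \eqref{eq:xode}. By \eqref{eq:remlow}, the remainders in $A[g]$ and $B[g]$ are at most a constant times
\[
\jap x^{-3/4}+\int\kappa(|x\xi|)|g(\xi)|\,d\xi.
\]
This does not depend on $t$. It is bounded in $L^2_x$ by Minkowski's inequality, since $\int_0^\infty\kappa(\tau)\tau^{-1/2}d\tau<\infty$.

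\smallskip
\emph{Step 3. The remainder for $N\ge2$.} Now $|\zeta|\ge1/2$ and $M\sim\jap x^{1/2}$. Let $\mathcal R(t,x)=\int\rho|g|\,d\xi$. By \eqref{eq:remhigh}, the remainders in $A[g]$, $B[g]$ and $\partial_xB[g]$ are at most a constant times $(1+N/M)\mathcal R$, $\mathcal R$ and $M\mathcal R$, respectively.

Let $\Delta=[-100N^2,-N^2/100]$. For $x\notin\Delta$ we have $|x+3t\xi^2|\gtrsim M^2+N^2$, so
\[
\mathcal R\lesssim\frac{M^{1/2}N^{1/2}}{M^2+N^2}.
\]
In this region, therefore, $\mathcal R\lesssim N^{-1}$, $M\mathcal R\lesssim1$ and $\|(1+N/M)\mathcal R\|_{L^2_xL^\infty_t}\lesssim1$.

For $x\in\Delta$ we have $M\sim N$. Put $\xi_0=(|x|/3t)^{1/2}$. Then $\mathcal R\lesssim(k*|g|)(\xi_0)+(k*|g|)(-\xi_0)$, where
\[
k(\xi)=\frac{\one_{|\xi|\lesssim N}}{1+N^{1/2}|\xi|},\qquad\|k\|_{L^1}\lesssim N^{-1/2+\e},\qquad\|k\|_{L^2}\lesssim N^{-1/4}.
\]
We have $|\partial_x\xi_0|\sim N^{-1}$ and $|\partial_t\xi_0|\sim N$. Young's inequality then gives
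\[
\|\one_\Delta\mathcal R\|_{L^\infty_tL^2_x}\lesssim N^\e,\qquad\|\one_\Delta\mathcal R\|_{L^\infty_xL^2_t}\lesssim N^{-1+\e},\qquad\|\one_\Delta\mathcal R\|_{L^\infty}\lesssim N^{-1/4}.
\]
The last bound yields $\|\one_\Delta\mathcal R\|_{L^2_xL^\infty_t}\lesssim N^{3/4}$, which completes the proof.
\end{proof}

The function $B[g]$ also contains frequencies much larger than $N$, carried by the oscillations of $S$. To isolate them, for $K\ge1$ and $t\in J$ we put
\[
\Sigma_K:=\big(1-\chi(x/K^2)\big)\frac{3t\,\partial_xS}x.
\]
By Lemma \ref{lem:V},
\begin{equation}\label{eq:Sigma}
|\Sigma_K|+\jap x^{-1/2}|\partial_x\Sigma_K|\lesssim\jap x^{-3/4}\one_{|x|\ge K^2}.
\end{equation}
By \eqref{eq:xode},
\begin{equation}\label{eq:gauge}
\partial_x\big(B[g]-2\Sigma_KC[g]\big)=-A[\xi g]+E_K[g],
\end{equation}
where $E_K[g]=2(S-\partial_x\Sigma_K)C[g]-4\mu\Sigma_KSB[g]$. By \eqref{eq:prim},
\begin{equation}\label{eq:EK}
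|E_K[g]|\lesssim\big(\jap x^{-1/4}\one_{|x|\le2K^2}+\jap x^{-1}\big)\big(|B[g]|+|C[g]|\big).
\end{equation}
The first factor on the right is $O(K^{1/2})$ in $L^2_x$.

\begin{lem}[Homogeneous estimate]\label{lem:hom}
For $0<\sigma<1/2$ we have $\|B[g]\|_{Y^\sigma(J)}\lesssim\|g\|_{L^2_{\sigma+\e}}$.
\end{lem}

\begin{proof}
First let $\supp g\subset D_N$ and $\|g\|_{L^2}=1$. Summing over dyadic $K$, write
\[
B[g]=\tilde v+\sum_{K\ge N}w_K,\qquad\tilde v=B[g]-2\Sigma_NC[g],\qquad w_K=2(\Sigma_K-\Sigma_{2K})C[g].
\]
By \eqref{eq:ptw}, \eqref{eq:Sigma} and \eqref{eq:xode}, the function $w_K$ is supported in $|x|\sim K^2$ and
\[
|w_K|+K^{-1}|\partial_xw_K|\lesssim N^{1/2}K^{-3/2}.
\]
Hence $\|w_K\|_K\lesssim(N/K)^{1/2}$. The same bounds give $|\Sigma_NC[g]|_N\lesssim1$ and $|\partial_x(\Sigma_NC[g])|\lesssim1$. With \eqref{eq:dyad}, this controls $|\tilde v|_N$ and $\|\partial_x\tilde v\|_{L^\infty_xL^2_t}$. The other two norms of $\partial_x\tilde v$ are controlled by \eqref{eq:gauge}, \eqref{eq:EK} and \eqref{eq:dyad}. Altogether, $\|\tilde v\|_N\lesssim N^\e$.

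For general $g$, apply this to each $\one_{D_N}g$ and collect the pieces of index $K$. Their sum has $\|\cdot\|_K$ norm at most a constant times
\[
K^\e\|g\|_{L^2(D_K)}+\sum_{N\le K}(N/K)^{1/2}\|g\|_{L^2(D_N)}\lesssim K^{-\sigma}\|g\|_{L^2_{\sigma+\e}}.\qedhere
\]
\end{proof}

The next bounds are uniform up to the blow-up time. This is where $s_*$ appears.

\begin{lem}[Bounds up to $t=0$]\label{lem:unif}
Let $0\le r<r'$. Uniformly for $t\in[0,1]$,
\[
\|\F_tf\|_{L^2_r}\lesssim\|f\|_{H^{r'}}\quad\text{if }r<1/2,\qquad\|\W_tg\|_{H^r}\lesssim\|g\|_{L^2_{r'}}\quad\text{if }r<s_*.
\]
Both families are strongly continuous on $[0,1]$, and $\W_t\F_tf=f$ for $f\in H^{r'}$. On $(0,1]$, the family $\W_t:L^2_{r'}\to H^r$ is strongly continuous for every $r<1/2$.
\end{lem}

\begin{proof}
Let $N>0$ be any real number, let $\|g\|_{L^2}=1$ and let $0<t\le1$. We claim that
\begin{equation}\label{eq:F0}
\|A[g](t)\|_{L^2}+\|B[g](t)\|_{L^2}\lesssim\jap N^\e\qquad\text{if }\supp g\subset[-N,N].
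\end{equation}
If $\supp g\subset\{N/2\le|\xi|\le N\}$, we also claim that
\begin{align}
\|B[g](t)\|_{\dot H^r}&\lesssim N^r\jap N^\e,&&0<r<s_*,\label{eq:F1}\\
\|A[g](t)\|_{\dot H^{-r}}&\lesssim N^{-r}\jap N^\e,&&0<r<1/2.\label{eq:F2}
\end{align}
For $t>0$, the bounds of the lemma follow from these by dyadic summation and duality. With $\lambda=t^{1/3}$ we have
\begin{equation}\label{eq:scal}
B[g](t,x)=\lambda^{-1}B[g(\cdot/\lambda)](1,x/\lambda),
\end{equation}
and likewise for $A$. Since $\jap{\lambda N}\le\jap N$, it suffices to prove the claims at $t=1$. There \eqref{eq:F0} follows from Lemma \ref{lem:dyad}, and \eqref{eq:F1} for $N\ge1$ follows from Lemma \ref{lem:hom}.

\smallskip
\emph{Step 1. Proof of \eqref{eq:F1} for $N\le1$.} By \eqref{eq:bdd},
\[
|A[\xi g]|\lesssim N^{3/2},\qquad|B[g]|+|C[g]|\lesssim N^{1/2}\big(1+(N\jap x)^{-a}\big).
\]
Write $B[g]=\tilde v+\sum_{K\ge1}w_K$ as in Lemma \ref{lem:hom}, now with $\tilde v=B[g]-2\Sigma_1C[g]$. We have $\|w_K\|_{\dot H^r}\lesssim N^{1/2-a}K^{r-1/2}$, and the sum over $K$ is $O(N^r)$.

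Cut $\tilde v$ smoothly into pieces supported in $\jap x\sim L$, for dyadic $1\le L\le1/N$, and one piece supported in $|x|\gtrsim1/N$. For $\jap x\sim L$, \eqref{eq:gauge} and \eqref{eq:EK} give
\[
|\tilde v|+L|\partial_x\tilde v|\lesssim N^{1/2}(NL)^{-a}.
\]
So the corresponding piece is $O(N^r(NL)^{s_*-r})$ in $\dot H^r$, and these bounds sum to $O(N^r)$. By \eqref{eq:F0}, \eqref{eq:gauge} and \eqref{eq:EK}, the last piece is $O(1)$ in $L^2$ and $O(N)$ in $\dot H^1$. So it is $O(N^r)$ in $\dot H^r$.

\smallskip
\emph{Step 2. Proof of \eqref{eq:F2}.} Let $1/q=1/2+r$, so that $q>1$ and $L^q\subset\dot H^{-r}$. By \eqref{eq:gauge}, for every $K\ge1$,
\[
A[g]=-\partial_x\psi_K+E_K[g/\xi],\qquad\psi_K=B[g/\xi]-2\Sigma_KC[g/\xi].
\]
Suppose first that $N\ge1$. For $K\le N$ we have
\[
\|\psi_K\|_{L^2}\lesssim N^\e(KN)^{-1/2},\qquad\|E_K[g/\xi]\|_{L^2}\lesssim(K/N)^{1/2}.
\]
Hence the part of $A[g]$ at frequency $K\in[1,N]$ is $O(N^\e(K/N)^{1/2})$ in $L^2$. For frequencies below $1$, take $K=1$ and use $\|E_1[g/\xi]\|_{L^q}\lesssim N^{-1/2}$. For frequencies above $N$, use \eqref{eq:F0}. Summing gives \eqref{eq:F2}.

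Suppose now that $N\le1$, and let $\chi_N=\chi(N\cdot)$. Since $|A[g]|\lesssim N^{1/2}$, we have $\|\chi_NA[g]\|_{L^q}\lesssim N^{-r}$. For $|x|\ge1/N$ we have $|B[g/\xi]|+|C[g/\xi]|\lesssim N^{-1/2}$. So, with $\psi=(1-\chi_N)\psi_1$,
\[
(1-\chi_N)A[g]=-\partial_x\psi+O\big(N^{-1/2}|x|^{-1}\one_{|x|\ge1/N}\big).
\]
The last term is $O(N^{-r})$ in $L^q$ and $O(1)$ in $L^2$. By \eqref{eq:F0}, $\|\psi\|_{L^2}\lesssim N^{-1}$ and $\|\partial_x\psi\|_{L^2}\lesssim1$. Interpolation gives $\|\partial_x\psi\|_{\dot H^{-r}}\lesssim N^{-r}$.

\smallskip
\emph{Step 3. Continuity and inversion.} On $(0,1]$, the continuity of $\W_t$ follows from \eqref{eq:scal} and Lemma \ref{lem:hom}.

Let $g\in C_c^\infty(\R\setminus\{0\})$. By Lemma \ref{lem:low}, $\W_tg(x)\to\W_0g(x)$ as $t\to0$, for $x\ne0$. For small $t$ we have $|\zeta|\le1$ on $\supp g$. Absorbing $e^{\pm it\xi^3}$ into $m_\pm$, we get from Lemma \ref{lem:wkb}
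\[
|\W_tg|\lesssim\mathcal Cg+\mathcal C\bar g+\jap x^{-3/4}+\int\kappa(|x\xi|)|g(\xi)|\,d\xi\in L^2_x.
\]
So the convergence holds in $L^2$. For $f\in C_c^\infty(\R)$, the function $\F_tf(\xi)$ is bounded, and it is continuous in $t\in[0,1]$ for each $\xi\ne0$. The uniform bounds, interpolation and density now give the estimates at $t=0$ and the strong continuity of both families.

Finally, \eqref{eq:compl} and density give $\W_1\F_1f=f$. The identity extends to $t>0$ by scaling, and to $t=0$ by continuity.
\end{proof}

We measure the nonlinearity, on an interval $I\subset J$, in the norms
\begin{gather*}
\|f\|_K^*:=\|f\|_{L^1_xL^2_t}+K^{-1}\|\partial_xf\|_{L^1_xL^2_t},\\
\|f\|_{Z^r(I)}:=\inf\Big\{\sup_KK^r\|f_K\|_K^*:\ f=\sum_Kf_K\Big\}.
\end{gather*}
For $1/4<\sigma<1/2$, put $\sigma^\sharp=\min(1/2,\,2\sigma-1/4)$. Observe that $\sigma^\sharp>\sigma$.

\begin{lem}[Multilinear estimates]\label{lem:tri}
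Let $1/4<\sigma<1/2$ and $0<r<\sigma^\sharp$. Then, uniformly in $I\subset J$,
\[
\|v_1v_2v_3\|_{Z^r(I)}\lesssim\prod_{j=1}^3\|v_j\|_{Y^\sigma(I)},\qquad\|Sv_1v_2\|_{Z^r(I)}\lesssim\prod_{j=1}^2\|v_j\|_{Y^\sigma(I)}.
\]
\end{lem}

\begin{proof}
By homogeneity, we may write $v_j=\sum v_{j,N_j}$ with $\|v_{j,N_j}\|_{N_j}\le N_j^{-\sigma}$. These series converge in $L^\infty_t(L^2\cap L^4)$. Using a smooth partition of unity, write $S=\sum S_M$, where $M\ge1$ is dyadic and
\[
|S_M|+M^{-1}|\partial_xS_M|\lesssim M^{-1/2}\one_{|x|\le2M^2}.
\]
Expand each product, and let $f_K$ collect the terms whose largest index is $K$. A derivative costs at most $K$ on any factor, so it is enough to estimate $\|f_K\|_{L^1_xL^2_t}$.

For $v_1v_2v_3$, put the factor of index $K$ in $L^\infty_xL^2_t$ and the other two in $L^2_xL^\infty_t$. This gives
\[
K^{-1-\sigma}\sum_{N_2,N_3\le K}(N_2N_3)^{3/4-\sigma}\lesssim K^{1/2-3\sigma}\le K^{1/4-2\sigma}.
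\]
For $Sv_1v_2$, we may assume $N_1\ge N_2$. If $K=N_1$, the same argument gives
\[
K^{-1-\sigma}\sum_{M,N_2\le K}M^{1/2}N_2^{3/4-\sigma}\lesssim K^{1/4-2\sigma}.
\]
If $K=M$, put $S_M$ in $L^\infty$, the next factor in $L^2_{t,x}$ and the last in $L^2_xL^\infty_t$. This gives
\[
K^{-1/2}\sum_{N_2\le N_1\le K}N_1^{-\sigma}N_2^{3/4-\sigma}\lesssim K^{-\sigma^\sharp+\e}.\qedhere
\]
\end{proof}

\begin{lem}[Duhamel's formula]\label{lem:duh}
Let $0<r<r'<1/2$. There is $\eta>0$ such that the following holds for every interval $I\subset J$, every $t_1\in I$ and every $f\in Z^{r'}(I)$. The integral
\[
\mathcal If(t):=\int_{t_1}^t\F_{t'}\partial_xf(t')\,dt'
\]
is continuous in $t$ with values in $L^2_r$, and
\begin{equation}\label{eq:duh}
\sup_{t\in I}\|\mathcal If(t)\|_{L^2_r}+\|\W_t\mathcal If(t)\|_{Y^r(I)}\lesssim|I|^\eta\|f\|_{Z^{r'}(I)}.
\end{equation}
For $g\in L^2_r$, the function $v=\W_t(g+\mathcal If(t))$ solves $\mathcal Lv=\partial_xf$. Conversely, every solution $v\in C(I,L^2)\cap L^\infty(I,H^\e)$ of this equation satisfies
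\begin{equation}\label{eq:conv}
\F_tv(t)=\F_{t_1}v(t_1)+\mathcal If(t).
\end{equation}
\end{lem}

Here $\mathcal If$ is defined by duality: for $h\in C_c^\infty(\R\setminus\{0\})$,
\[
\int h\,\mathcal If(t)\,d\xi=-\frac1{i\pi}\int_{t_1}^t\!\!\int f\,\partial_xA^-[h]\,dx\,dt'.
\]

\begin{proof}
\emph{Step 1. A dual estimate.} Let $\supp h\subset D_N$, $\|h\|_{L^2}=1$ and $\|f\|_K^*=1$. We claim that
\begin{equation}\label{eq:dual}
\Big|\iint_{I\times\R}\partial_xf\,A[h]\Big|\lesssim N^\e\min(1,K/N)^{1/2}.
\end{equation}
If $K\ge N$, integrate by parts. We have $\partial_xA[h]=B[\xi h]$, which is $O(N^\e)$ in $L^\infty_xL^2_t$ by \eqref{eq:dyad}.

If $K<N$, write $A[h]=-\partial_xB[h/\xi]+2S\gamma$, with $\gamma=C[h/\xi]$. By \eqref{eq:dyad}, the first term contributes $O(KN^{\e-1})$. By \eqref{eq:ptw} and \eqref{eq:xode}, $|\gamma|+|\partial_x\gamma|\lesssim N^{-1/2}$. Hence
\[
\big|(1-\chi(x/K^2))S\gamma\big|\lesssim(KN)^{-1/2},\qquad\big|\partial_x\big(\chi(x/K^2)S\gamma\big)\big|\lesssim(K/N)^{1/2}.
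\]
Pair the first function with $\partial_xf$ and the second with $f$. This proves \eqref{eq:dual}.

\smallskip
\emph{Step 2. Proof of \eqref{eq:duh}.} Let $f=\sum f_K$ with $\|f_K\|_K^*\le K^{-r'}$. Fix $N$ and $K$, and expand in Fourier series on $[0,1]$:
\[
\one_I(t)\one_{D_N}(\xi)\,\F_t\partial_xf_K(t)(\xi)=\sum_{n\in\mathbb Z}e^{2\pi int}g_n(\xi).
\]
Since $A^-$ is bounded and $L^1_xL^2_t\subset L^2_tL^1_x$, the left side is $O(N^{1/2}K^{1-r'})$ in $L^2_{t,\xi}$. Therefore
\[
\Big(\sum_n\|g_n\|_{L^2}^2\Big)^{1/2}\lesssim NK^{1-r'},\qquad\|g_n\|_{L^2}\lesssim|I|^{1/2}NK^{1-r'}.
\]
Applying \eqref{eq:dual} to $e^{-2\pi int}f_K$, we also get
\[
\|g_n\|_{L^2}\lesssim N^\e\min(1,K/N)^{1/2}K^{-r'}.
\]
Use these three bounds with the weights $\eta$, $2\eta$ and $1-3\eta$. By H\"older's inequality in $n$,
\[
\sum_n\frac{\|g_n\|_{L^2}}{\jap n}\lesssim|I|^\eta(NK)^{3\eta}N^\e\min(1,K/N)^{(1-3\eta)/2}K^{-r'}.
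\]
Since $r<r'<1/2$, the right side multiplied by $N^{r+\e}$ is summable in $N$ and $K$ when $\eta$ and $\e$ are small. Moreover, $|\int_{t_1}^te^{2\pi int'}dt'|\lesssim1/\jap n$. Relabelling the triples $(N,K,n)$, we obtain
\[
\mathcal If(t)=\sum_j\phi_j(t)g_j,\qquad\sum_j\|\phi_j\|_{L^\infty}\|g_j\|_{L^2_{r+\e}}\lesssim|I|^\eta,
\]
with continuous scalar functions $\phi_j$. Multiplication by a bounded function of $t$ is bounded on $Y^r(I)$. So \eqref{eq:duh} follows from Lemma \ref{lem:hom}.

\smallskip
\emph{Step 3. The equation.} By \eqref{eq:tode} and density, $\mathcal L\W_tg=0$. If $f\in C_c^\infty$, then $\mathcal L(\W_t\mathcal If)=\W_t\F_t\partial_xf=\partial_xf$. The general case follows from \eqref{eq:duh}, since $f$ is a limit of test functions in $Z^{r'-\e}(I)$.

Conversely, let $\varphi=A^-[h]$ with $h\in C_c^\infty(\R\setminus\{0\})$. By \eqref{eq:tode}, $\varphi$ solves the adjoint equation. We have $\varphi(t)\in L^2$, and $\varphi$, $\partial_x\varphi$, $\partial_x^2\varphi$ are bounded by \eqref{eq:xode} and \eqref{eq:bdd}. Test the equation for $v$ against $\chi(x/R)\varphi$. The terms containing a derivative of the cut-off are $O(R^{-1/2})$, because $v\in L^\infty_tL^2_x$ and $f\in L^1_{t,x}$. Letting $R\to\infty$ gives \eqref{eq:conv}.
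\end{proof}

\section{Proof of the main result}\label{sec:proof}

By scaling we may assume $T=1$, and we write $X^\sigma=X^\sigma(1)$. Until the proof of Proposition \ref{prop:sharp} we assume $a<1/2$.

For $\lambda\in\{1,1/2,1/4,\dots\}$, put $g^\lambda(\xi)=g(\xi/\lambda)$. From the definitions,
\begin{gather}
(\W_\cdot\,g)_\lambda(t)=\W_tg^\lambda,\qquad\F_t\big(v_\lambda(t)\big)=\big(\F_{\lambda^3t}\,v(\lambda^3t)\big)^\lambda,\label{eq:cov}\\
\lambda^{1/2+r}\|g\|_{L^2_r}\le\|g^\lambda\|_{L^2_r}\le\lambda^{1/2}\|g\|_{L^2_r},\qquad r\ge0.\label{eq:dil}
\end{gather}
Lemma \ref{lem:hom} therefore gives
\begin{equation}\label{eq:linX}
\|\W_tg\|_{X^\sigma}\lesssim\|g\|_{L^2_{\sigma+\e}}.
\end{equation}

For $v\in X^\sigma$ with $\sigma>1/4$, we define
\[
\mathcal E[v](t):=\int_0^t\F_{t'}\partial_x\mathcal N(v)(t')\,dt'
\]
by summing over the intervals $[\lambda^3/8,\lambda^3]$. The next lemma shows that the sum converges.

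\begin{lem}[Summation up to the blow-up time]\label{lem:sum}
Let $1/4<\sigma<r<\sigma^\sharp$, and let $\|v\|_{X^\sigma},\|\tilde v\|_{X^\sigma}\le R$. Then $\mathcal E[v]\in C([0,1],L^2_r)$. For dyadic $\lambda_0\le1$, the difference $E=\mathcal E[v]-\mathcal E[\tilde v]$ satisfies
\[
\sup_{t\le\lambda_0^3}\|E(t)\|_{L^2_r}+\|\W_tE(t)\|_{X^\sigma(\lambda_0^3)}\lesssim\lambda_0^{1/2-r}(R+R^2)\|v-\tilde v\|_{X^\sigma(\lambda_0^3)}.
\]
\end{lem}

\begin{proof}
Let $d=(R+R^2)\|v-\tilde v\|_{X^\sigma(\lambda_0^3)}$ and let $\lambda\le\lambda_0$ be dyadic. Choose $r'\in(r,\sigma^\sharp)$. Each term of $\mathcal N$ is at least quadratic, so Lemma \ref{lem:tri} gives
\[
\|\mathcal N(v_\lambda)-\mathcal N(\tilde v_\lambda)\|_{Z^{r'}(J)}\lesssim\lambda d.
\]
As $S_\lambda=S$, for $t\in J$ the increment
\[
E_\lambda(t):=\Big(\int_{\lambda^3}^{\lambda^3t}\F_{t'}\partial_x\big(\mathcal N(v)-\mathcal N(\tilde v)\big)\,dt'\Big)^\lambda
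\]
equals $\mathcal I(\mathcal N(v_\lambda)-\mathcal N(\tilde v_\lambda))(t)$, with $t_1=1$. By \eqref{eq:duh},
\[
\sup_{t\in J}\|E_\lambda(t)\|_{L^2_r}+\|\W_tE_\lambda(t)\|_{Y^\sigma(J)}\lesssim\lambda d.
\]
By \eqref{eq:dil}, the oscillation of $E$ on $[\lambda^3/8,\lambda^3]$ is $O(\lambda^{1/2-r}d)$ in $L^2_r$. Since $r<1/2$, this is summable over $\lambda\le\lambda_0$. We obtain the first bound and, taking $\tilde v=0$, the convergence and continuity of $\mathcal E[v]$.

Finally, by \eqref{eq:cov}, the rescaling of $\W_tE(t)$ to $J$ is $\W_t\big(E(\lambda^3)^\lambda\big)+\W_tE_\lambda(t)$. By Lemma \ref{lem:hom} and \eqref{eq:dil}, its $Y^\sigma(J)$ norm is $O(\lambda^{1/2}\lambda_0^{1/2-r}d+\lambda d)$. This gives the second bound.
\end{proof}

\begin{prop}[Uniqueness]\label{prop:uniq}
Two solutions $v,\tilde v\in X(1)$ of \eqref{eq:v} that agree at some time $t_0\in[0,1]$ agree on $[0,1]$.
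\end{prop}

\begin{proof}
Choose $\sigma>1/4$ such that both solutions lie in $X^\sigma$, and let $\sigma<r<\sigma^\sharp$. Put $w=v-\tilde v$ and $E=\mathcal E[v]-\mathcal E[\tilde v]$. By \eqref{eq:conv} and \eqref{eq:cov},
\begin{equation}\label{eq:w}
\F_tw(t)=\F_{t_1}w(t_1)+E(t)-E(t_1),\qquad t,t_1\in(0,1].
\end{equation}

Suppose that $w(t_1)=0$ for some $t_1>0$. Apply $\W_t$ to \eqref{eq:w}, and rescale so that $t_1\in J$. On an interval $I\subset J$ containing $t_1$, Lemmas \ref{lem:tri} and \ref{lem:duh} give
\[
\|w\|_{Y^\sigma(I)}\le C|I|^\eta\|w\|_{Y^\sigma(I)},
\]
with $C$ independent of $I$. So $w=0$ near $t_1$. The set of zeros of $w$ is thus open and closed in $(0,1]$, and $w=0$ on $[0,1]$ by continuity.

Suppose now that $w(0)=0$. Let $h\in C_c^\infty(\R\setminus\{0\})$. By \eqref{eq:F0},
\[
\Big|\int h\,\F_{t_1}w(t_1)\,d\xi\Big|\le C(h)\|w(t_1)\|_{L^2}\to0\quad\text{as }t_1\to0.
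\]
So \eqref{eq:w} gives $\F_tw(t)=E(t)$, and hence $w=\W_tE(t)$. By Lemma \ref{lem:sum},
\[
\|w\|_{X^\sigma(\lambda_0^3)}\le C\lambda_0^{1/2-r}\|w\|_{X^\sigma(\lambda_0^3)}.
\]
Thus $w=0$ for small $t>0$, and the first case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis on $\alpha$ means that $a<1/2$. Since $2s-1/4>s$, we can fix $\sigma$ with $1/4<\sigma<s<\sigma^\sharp$. For $v\in X^\sigma$, define
\[
g[v](t):=\F_{t_0}z+\mathcal E[v](t)-\mathcal E[v](t_0),\qquad\Psi[v](t):=\W_t\,g[v](t).
\]
By Lemma \ref{lem:unif}, $\|\F_{t_0}z\|_{L^2_r}\lesssim\|z\|_{H^s}$ for every $r<s$, uniformly in $t_0\in[0,1]$. Apply \eqref{eq:linX}, and Lemma \ref{lem:sum} with $r=s$ and $\lambda_0=1$. On the ball of radius $R\le1$ in $X^\sigma$ we obtain
\[
\|\Psi[v]\|_{X^\sigma}\le C_0\|z\|_{H^s}+C_0R^2,\qquad\|\Psi[v]-\Psi[\tilde v]\|_{X^\sigma}\le C_0R\|v-\tilde v\|_{X^\sigma}.
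\]
Take $R=2C_0\|z\|_{H^s}$. If $\delta$ is small, $\Psi$ is a contraction of this ball. Let $v$ be its fixed point, and let $g=g[v]$.

For a second datum $\tilde z$, the same estimates give $\|v-\tilde v\|_{X^\sigma}\lesssim\|z-\tilde z\|_{H^s}$. Consequently, for every $r<s$, we have $g\in C([0,1],L^2_r)$ and
\begin{equation}\label{eq:glip}
\sup_{0\le t\le1}\|g(t)-\tilde g(t)\|_{L^2_r}\lesssim\|z-\tilde z\|_{H^s}.
\end{equation}
Since $v(t)=\W_tg(t)$, Lemma \ref{lem:unif} gives the continuity statements in (i) and (ii), the estimate \eqref{eq:lip}, and $v(t_0)=\W_{t_0}\F_{t_0}z=z$. As $s_*>0$, we have in particular $v\in X(1)$.

By Lemma \ref{lem:duh} and scaling, $v$ solves \eqref{eq:v} inside each interval $[\lambda^3/8,\lambda^3]$. Being continuous in time, it solves \eqref{eq:v} on $(0,1)$. Uniqueness is Proposition \ref{prop:uniq}. Applying it to $v$ and $\bar v$ shows that $v$ is real.

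Finally, by \eqref{eq:scal},
\[
t^{1/3}u(t,t^{1/3}\cdot)-V=\W_1\big(g(t,\cdot/t^{1/3})\big).
\]
So \eqref{eq:rate} follows from Lemma \ref{lem:hom}, the upper bound in \eqref{eq:dil}, which holds for all $\lambda\in(0,1]$, and \eqref{eq:glip} with $\tilde z=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(i) The function $v$ is jointly continuous. Hence $w^\lambda(t,x):=v(\lambda^3t,\lambda x)$ tends to the constant $v(0,0)$ locally uniformly as $\lambda\to0$. By \eqref{eq:v},
\[
\mathcal Lw^\lambda=2\mu\,\partial_x\big(3\lambda S(w^\lambda)^2+\lambda^2(w^\lambda)^3\big).
\]
In the limit we get $v(0,0)\,\partial_x(S^2)=0$ for $t>0$. Since $V\ne0$ and $V$ tends to $0$ at infinity, $V^2$ is not constant. Thus $v(0,0)=0$.

(ii) Here $0<a<1$. Let $F$ be the eigenfunction with $G_0=(0,1,-\sgn\alpha)^T$. It is real for $\zeta>0$, and $\mathbb JG_0=-(\sgn\alpha)G_0$. Take $0\le g\in C_c^\infty((1,2))$ with $g\ne0$, and put $v=B[g]$. Then $\mathcal Lv=0$.

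In Lemmas \ref{lem:dyad} and \ref{lem:hom}, the hypothesis $a<1/2$ served only to handle the singularity at $\xi=0$. It is not needed when the supports stay away from $0$. So these lemmas and \eqref{eq:scal} give $v\in C((0,1],H^s)$ for all $s<1/2$.

By \eqref{eq:frob} and \eqref{eq:Gamma0}, for $x,\xi>0$ with $x\xi<1$,
\[
B(0,x,\xi)=(x\xi)^{-a}\Big(e^{-2c_+\sgn\alpha}+O\big((x\xi)^{1-a}\big)\Big).
\]
Hence $v(t,x)\to v(0,x)$ as $t\to0$ for $x\ne0$, and $v(0,x)\gtrsim x^{-a}$ for small $x>0$. By Fatou's lemma, $\|v(t)\|_{L^{1/a}(0,1)}\to\infty$. The space $H^{\max(s_*,0)}(\R)$ embeds in $L^{1/a}(0,1)$, so the first assertion follows.

Assume finally that $|\alpha|<1/4$. Let $v^\tau$ be the solution given by Theorem \ref{thm:main} for $t_0=T=1$ and $z=\tau v(1)$, with $\tau>0$ small. By \eqref{eq:conv}, $\W_t\F_1v(1)=v(t)$. By Lemma \ref{lem:sum}, $v^\tau=\tau v+O(\tau^2)$ in $L^\infty_tL^2_x$. If \eqref{eq:lip} held for $r=s_*$ and $\tilde z=0$, we could divide by $\tau$ and let $\tau\to0$. This would bound $\|v(t)\|_{H^{s_*}}$ on $(0,1]$, a contradiction.
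\end{proof}

\end{document}
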